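\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\C{\mathbf{C}}
\def\N{\mathbf{N}}
\def\Z{\mathbf{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\Hom{\mathrm{Hom}}
\def\Re{\mathop{\mathrm{Re}}}
\def\xx{\mathbf{x}}

\title{Strong convergence of random permutation\\ representations of surface groups with\\ matrix coefficients of optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
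Let $\G$ be an orientable surface group of genus at least two. Magee, Puder and van Handel proved that a uniformly random action of $\G$ on $n$ points, restricted to the vectors of sum zero, converges strongly to the regular representation. Their estimate allows matrix coefficients of dimension $d=o(n)$. We prove that strong convergence persists whenever $\log d=o(n\log n)$, and that it fails at $d=n^{cn}$ for every $c>0$. The same sharp threshold follows for independent uniformly random permutations.

The proof is a bootstrap: control of all coefficients of dimension $k$ gives control of any given coefficients of dimension $k^{cn}$. It rests on a tail bound for a random matching between entangled subspaces, on the behavior of eigenvectors near the walls of the Cayley graph, and on a way of resampling a random action of $\G$.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $g\ge2$ and let
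\begin{equation}\label{eq:pres}
\G=\langle a_1,b_1,\ldots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle .
\end{equation}
Let $\phi_n$ be uniformly distributed on $\Hom(\G,S_n)$, let $\pi_n$ be the resulting representation on the vectors in $\C^n$ whose coordinates sum to zero, and let $\lambda$ be the left regular representation. For
\[
x=\sum_\gamma x_\gamma\otimes\gamma\in\mathrm M_d(\C)\otimes\C[\G]
\]
and a unitary representation $\pi$, write $\pi(x)=\sum_\gamma x_\gamma\otimes\pi(\gamma)$. We call $d$ the \emph{dimension} of $x$, and write $|x|$ for the largest word length in its support.

Magee, Puder and van Handel \cite[Thm.~1.1]{MPvH} proved that $\|\pi_n(x)\|\to\|\lambda(x)\|$ in probability for each fixed $x$. The quantitative form of their theorem \cite[Thm.~6.1]{MPvH} states that for $x\ne0$,
\begin{equation}\label{eq:MPvH}
\P\big[\|\pi_n(x)\|\ge(1+\eps)\|\lambda(x)\|\big]\le C(g,|x|)\,\eps^{-C(g)}\,\frac dn ,
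\end{equation}
which is informative for $d=o(n)$. We determine how large $d$ can be.

\begin{thm}\label{thm:main}
For every $\ell\in\N$ and $0<\eps<1$ there are $c,C>0$, depending only on $g,\ell,\eps$, such that the following holds. If $n\ge2$, $d\le n^{cn}$, and $x\in\mathrm M_d(\C)\otimes\C[\G]$ has $|x|\le\ell$, then
\[
\P\Big[\big|\|\pi_n(x)\|-\|\lambda(x)\|\big|>\eps\|\lambda(x)\|\Big]\le Cn^{\eps-1}.
\]
\end{thm}

The range of dimensions cannot be enlarged.

\begin{thm}\label{thm:sharp}
For every $c>0$ there are $\eps>0$ and, for all large $n$, elements $x_n$ of dimension at most $n^{cn}$ with $|x_n|=1$, such that $\|\lambda(x_n)\|\le1-\eps$ and $\P[\|\pi_n(x_n)\|\ge1]\to1$.
\end{thm}

Thus, given a sequence $(d_n)$, we have $\|\pi_n(x_n)\|/\|\lambda(x_n)\|\to1$ in probability for all nonzero $x_n$ of dimension $d_n$ and bounded length \emph{if and only if}
\[
\log d_n=o(n\log n).
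\]
For example, let $\rho_n$ be any deterministic unitary representations of $\G$ with $\log\dim\rho_n=o(n\log n)$. As $\rho_n\otimes\lambda$ is a multiple of $\lambda$, the representations $\rho_n\otimes\pi_n$ converge strongly to $\lambda$ in probability. We also obtain the threshold for free groups.

\begin{cor}\label{cor:free}
Theorems \ref{thm:main} and \ref{thm:sharp} hold with $\G$ replaced by a free group of finite rank at least two, that is, for independent uniformly random permutations.
\end{cor}

The results of \cite{MPvH} are an input to our proof. We do not improve their rate of convergence: one of our steps uses compactness, so the dependence of $c$ and $C$ on $\eps$ is not explicit.

\subsection{New ingredient I: Matchings between entangled subspaces}

Our main estimate, Proposition \ref{prop:boot}, says that if the norm bound holds simultaneously for \emph{all} coefficients of dimension $k$, then it is likely to hold for any \emph{given} coefficients of dimension $k^{cn}$. We use it twice. By \eqref{eq:MPvH} we may take $k$ to be a large constant, which gives dimension $e^n$. A net argument then allows $k=n^{1/3}$, which gives dimension $n^{cn}$.

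The hypothesis implies that eigenvectors of outlying eigenvalues are highly entangled between $\C^d$ and $\C^n$. We show that a random matching is very unlikely to correlate two spaces of such vectors. In a moment expansion, every distinct edge of the matching costs a factor $k^{-c}$. This is the source of the logarithm in Theorem \ref{thm:main}.

\subsection{New ingredient II: Eigenvectors and walls}

A lift of a simple closed curve cuts the Cayley graph of $\G$ in two along a wall. An eigenfunction whose eigenvalue exceeds $\|\lambda(x)\|$ can be corrected so that it vanishes near the wall and remains an eigenfunction on each side. We prove that for some wall, the two corrected halves are correlated (Proposition \ref{prop:wall}). This statement is deterministic and does not involve the dimension.

\subsection{New ingredient III: Resampling a handle}

To combine these two facts, the edges across a wall must behave like a random matching, which the relation in \eqref{eq:pres} appears to forbid. We show that after forgetting a small part of one generator, a generator of a second handle can be cut into linearly many short pieces and reassembled at random. Probabilities are distorted only by a factor $e^{o(n)}$ (Lemma \ref{lem:resample}).

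\subsection{Prior results}

\subsubsection*{Strong convergence}

Strong convergence of independent random permutations is due to Bordenave and Collins \cite{BC19}. The polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH} gave a quantitative proof, which was extended to surface groups in \cite{MPvH}. For independent permutations, Cassidy \cite{Cas} treats higher dimensional representations of $S_n$, and Parraud \cite{Par} studies tail probabilities for fixed coefficients.

\subsubsection*{Large coefficients}

Pisier \cite{Pis} studied coefficients of exponentially large dimension for $n\times n$ Gaussian matrices, and showed that norm convergence fails at dimension $e^{Cn^2}$. Like his example, Theorem \ref{thm:sharp} uses a direct sum over possible outcomes. For Haar unitaries, dimension $\exp(n^\alpha)$ was reached by Bordenave and Collins \cite{BC23} and, with a better exponent, by Magee and de la Salle \cite{MdlS}. Chen, Garza-Vargas and van Handel \cite{CGvH} reached $e^{o(n)}$. See \cite{vH} for the problem of the optimal dimension. For permutation models, the largest ranges that we know of in the literature are quasi-polynomial for free groups \cite{BC23} and $o(n)$ for surface groups \cite{MPvH}.

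\subsubsection*{Techniques}

Recording the revealed entries of a random permutation in an auxiliary Hilbert space is an idea from quantum query complexity \cite{Zha,MH,Car}. Lemma \ref{lem:finetti} is a simple version of the de Finetti theorems of \cite{BCY,BH}, proved by the measure-and-condition argument of \cite{BH}. The isometries in \S\ref{sec:walls} are modeled on those of Julg--Valette \cite{JV} and Pytlik--Szwarc \cite{PS}. The grouping of weights in Lemma \ref{lem:split} comes from \cite{RWZ,Ele}. Matching pieces of orbits is familiar from sofic approximations of amalgams \cite{ES}, and the combination of a cavity with resampling from work on random regular graphs such as \cite{HY}.

\subsection{Paper organization}

The resampling is constructed in \S\ref{sec:resample} and used in \S\ref{sec:small} to control vectors of small support. Sections \ref{sec:match} and \ref{sec:walls}, on matchings and on walls, do not depend on what precedes them. The bootstrap is proved in \S\ref{sec:boot}, and the results stated above in \S\ref{sec:final}.

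\subsection{Notation}

We fix $\ell$ and $\eps$. Positive constants $c,C$ may change from line to line and depend on fixed parameters, but never on $n$, $d$ or $x$. We assume throughout that $n$ is large. Call $x$ \emph{normalized} if $x=x^*$, $|x|\le\ell$ and $\|\lambda(x)\|\le1$. Its coefficients are then contractions.

Let $B_j$ be the ball of radius $j$ in $\G$. We abbreviate $\phi=\phi_n$ and $\gamma i=\phi(\gamma)(i)$. A $\G$-set is viewed as a graph, with an edge from $i$ to $si$ for each generator $s$. Vectors in $\C^d\otimes\C^n$ are written $\xi=(\xi_i)_{i\in[n]}$ with $\xi_i\in\C^d$. We denote by $1_E$ the projection onto the vectors supported on $E$, and by $J$ the projection onto the constant vectors, so that $\|J1_E\|=\sqrt{|E|/n}$. Regarding $\phi$ as a representation on $\C^n$, we have $\phi(x)(1-J)=\pi_n(x)\oplus0$.

Besides \eqref{eq:MPvH}, we quote the following facts about $\phi_n$. By \cite[Thm.~3.3 and \S6]{MPvH}, for self-adjoint $y\in\C[\G]$ and $s>0$,
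\begin{equation}\label{eq:long}
\P\big[\|\pi_n(y)\|\ge\|\lambda(y)\|+s\big]\le\frac{C(g)}n\Big(\frac{|y|\,\|y\|_{\ell^1}}{s}\Big)^{C'(g)}.
\end{equation}
By \cite[Thm.~1.2]{MP}, for each fixed $\gamma\ne1$,
\begin{equation}\label{eq:fix}
\E\,\#\{i:\gamma i=i\}=O(1).
\end{equation}
Finally (see \cite{LS}), with sums over the irreducible characters of $S_n$ and $s>0$ fixed,
\begin{equation}\label{eq:zeta}
|\Hom(\G,S_n)|=n!^{2g-1}\sum_\chi\chi(1)^{2-2g},\qquad\sum_\chi\chi(1)^{-s}=2+O(n^{-s}).
\end{equation}

\section{Resampling a handle}\label{sec:resample}

Write $a,t,u,b$ for $a_1,b_1,a_2,b_2$. The relation in \eqref{eq:pres} becomes
\[
tat^{-1}=w,\qquad\text{where}\quad w=ubu^{-1}v,\quad v=b^{-1}[a_3,b_3]\cdots[a_g,b_g]\,a .
\]
So $\G$ is an HNN extension of the free group $F$ on the generators other than $t$. Fix $0<\alpha\le\frac14$ and $0<\theta<1$, and put $\nu=\lceil n^\alpha\rceil$. Let $\Omega_0$ be the event that the permutations $a$ and $b$ each have at most $\nu$ cycles. On $\Omega_0$ the centralizer of $a$ in $S_n$ has at most $n^\nu$ elements.

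\begin{lem}\label{lem:cycles}
$\P[\Omega_0]=1-O(1/n)$.
\end{lem}

\begin{proof}
By the Frobenius formula, a given generator is sent to $\sigma\in S_n$ by exactly $n!^{2g-2}\sum_\chi\chi(\sigma)^2\chi(1)^{2-2g}$ homomorphisms. Its law therefore has density at most $\sum_\chi|\chi(\sigma)|/\chi(1)$ with respect to the uniform measure. By \eqref{eq:zeta}, this density is bounded in $L^2$. For uniform $\sigma$ the mean of $2^{\#\text{cycles}}$ is $n+1$. Markov's inequality and Cauchy--Schwarz give $\P[\Omega_0^c]\le C((n+1)2^{-\nu})^{1/2}$.
\end{proof}

On $\Omega_0$, divide the cycles of $b$ by a fixed rule into at most $2\nu$ \emph{arcs}, each consisting of at most $\lceil n/\nu\rceil$ consecutive points. Choose each arc independently with probability $\theta$. Let $I$ be the union of the chosen arcs, and let $I^\circ$ be $I$ with the first point of each arc removed. The \emph{frame} $\mathcal F$ consists of the set $I$, the permutations assigned to all generators except $t$ and $u$, and the restriction of $u$ to $[n]\setminus I^\circ$.

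We \emph{cut} the step $i\to wi$ of the permutation $w$ if $wi\in ub(I)$. There are $|I|$ cuts. The cycles of $w$ that contain a cut fall into paths, which we call \emph{segments}. The length of a segment is its number of points.

The step $i\to wi$ is uncut exactly when $vi=uj$ for some $j\notin I$. In that case $wi=ubj$, and $bj\notin I^\circ$. Hence the frame determines the uncut steps and the segments, and the path that spells an uncut step uses only edges recorded in the frame.

Let $\mathcal T(\mathcal F)$ be the set of $t\in S_n$ such that $tat^{-1}$ agrees with $w$ on all uncut steps. Let $G(\mathcal F)\le S_n$ be the group that permutes segments of equal length, preserving the order within segments and fixing all other points. Then
\[
G(\mathcal F)\,\mathcal T(\mathcal F)=\mathcal T(\mathcal F).
\]
Define a measure $\Q$ of total mass at most one as follows. Choose a uniform element of $\Hom(F,S_n)$, then $I$ as above, then $t$ uniformly in $\mathcal T(\mathcal F)$. Discard the outcome if $\Omega_0$ fails or $\mathcal T(\mathcal F)$ is empty. Under $\Q$, the law of $t$ given $\mathcal F$ is invariant under left multiplication by $G(\mathcal F)$.

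\begin{lem}\label{lem:resample}
For any set $\mathcal A$ of pairs $(\mathcal F,t)$, we have\[
\P[\Omega_0,\ (\mathcal F,\phi(t))\in\mathcal A]\le n^{3\nu}\,\Q[\mathcal A].
\]
\end{lem}

\begin{proof}
The pair $(\mathcal F,t)$ determines $ubu^{-1}=tat^{-1}v^{-1}$, as well as $u$ at the first point of each arc. It therefore determines $u$, and hence $\phi$. By \eqref{eq:zeta}, each pair that occurs has $\P$-probability at most $\P[I\mid b]/n!^{2g-1}$. Its $\Q$-measure is
\[
\P[I\mid b]\,\frac{|I^\circ|!}{n!^{2g-1}\,|\mathcal T(\mathcal F)|}.
\]
There are $|I|!$ permutations that extend the uncut steps, and each has at most $n^\nu$ representations as $tat^{-1}$. Thus $|\mathcal T(\mathcal F)|\le|I|!\,n^\nu\le|I^\circ|!\,n^{3\nu}$.
\end{proof}

\begin{lem}\label{lem:segments}
There is $L=L(\alpha,\theta)$ such that with probability $1-O(1/n)$, the homomorphism $\phi$ lies in $\Omega_0$ and has the following properties.
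\begin{enumerate}
\item All but $O(\nu)$ points have probability at least $1-\theta$, over the choice of $I$, of lying in a segment of length at most $L$.
\item With probability $1-o(1)$ over $I$, there are at least $cn$ segments of each length $1,\ldots,L$.
\end{enumerate}
\end{lem}

\begin{proof}
The images of the arcs under $ub$ form a partition of $[n]$ into \emph{cells}. For fixed $h>j\ge1$, call $i$ \emph{$(h,j)$-bad} if $i,wi,\ldots,w^{h-1}i$ meet at most $h-j$ cells. We claim that with probability $1-O(1/n)$ there are $O(s)$ such points, where $s=\lceil n\nu^{-j/2}+8\nu/\alpha\rceil$.

On $\Omega_0$, at most $h\nu$ points lie on $w$-cycles shorter than $h$. It thus suffices to exclude $s$ disjoint $w$-paths of $h$ distinct points, each meeting at most $h-j$ cells. For a uniform element of $\Hom(F,S_n)$, the permutation $w$ is uniform and independent of $u,b$, since $a$ occurs once in $w$. At most $Cn^h\nu^{-j}$ tuples in $[n]^h$ meet at most $h-j$ cells. Any $k$ prescribed values of a uniform permutation have probability at most $(e/n)^k$. So the $s$ paths exist with probability at most
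\[
\frac1{s!}(Cn^h\nu^{-j})^s(e/n)^{s(h-1)}\le(Cn\nu^{-j}/s)^s\le n^{-2\nu}.
\]
On $\Omega_0$ the law of $\phi|_F$ is at most $n^\nu$ times the uniform law, by \eqref{eq:zeta} and the bound on centralizers. The claim follows.

For (1), take $j=\lceil2/\alpha\rceil$, take $h$ with $2(1-\theta)^{h-j}\le\theta$, and set $L=2h$. All but $O(\nu)$ points then have, with probability at least $1-\theta$, a cut within $h$ steps on each side.

For (2), only $o(n)$ points are $(L+1,1)$-bad. Each remaining point begins a segment of length $h\le L$ with probability $\theta^2(1-\theta)^{h-1}$. Each of these events is independent of all but $O(n/\nu)$ of the others, so Chebyshev's inequality applies.
\end{proof}

Segments of length at most $L$ will be called \emph{short}.

\section{Vectors of small support}\label{sec:small}

This section shows that small sets do not carry outliers, whatever the dimension.

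\begin{prop}\label{prop:small}
There is $\delta_0>0$ such that with probability $1-O(n^{\eps-1})$,
\begin{equation}\label{eq:small}
\|1_E\phi(x)1_E\|\le1+\eps/4\quad\text{for all normalized $x$ and all $E$ with }|E|\le\delta_0n .
\end{equation}
\end{prop}

Call a finite subset $E$ of a $\G$-set \emph{$(\eta,D)$-fragile} if it can be partitioned into sets of diameter at most $D$ in the ambient graph, with at most $\eta|E|$ edges joining different parts.

\begin{lem}\label{lem:split}
There is $\eta=\eta(g,\ell,\eps)\in(0,1)$ with the following property. Let $X$ be the image of a normalized element in a permutation representation of $\G$, and let $E$ be a finite set such that all subsets of $B_\ell E$ are $(\eta,D)$-fragile. Then
\[
\|1_EX1_E\|\le\frac\eps4+\sup_{\operatorname{diam}E'\le D}\|1_{E'}X1_{E'}\| .
\]
\end{lem}

\begin{proof}
Let $\xi$ be a unit vector supported in $E$, and put $m_i=\|\xi_i\|^2$. Given a partition of its support, $\langle X\xi,\xi\rangle$ differs from the sum of $\langle X1_{E'}\xi,1_{E'}\xi\rangle$ over the parts by at most $\sum\sqrt{m_im_{\gamma i}}$. Here the sum runs over the pairs $(i,\gamma)$ with $\gamma\in B_\ell$ for which $i$ and $\gamma i$ lie in different parts. Call this sum the cost.

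First partition by the value of $\lfloor z+s^{-1}\log m_i\rfloor$, where $s$ is a large constant and $z$ is uniform in $[0,1]$. Since $\sqrt{mm'}\,|\log m-\log m'|\le|m-m'|$, some $z$ has cost at most $2|B_\ell|/s$. Next refine each part $E'$ using the fragility of $B_\ell E'$. This separates at most $C\eta|E'|$ further pairs, as each newly separated pair is connected by a path of length at most $\ell$ in $B_\ell E'$ through a joining edge. The weights in $E'$ are within a factor $e^s$ of one another, so the total additional cost is at most $C\eta e^s$. Choose $s$ and then $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Take $\eta$ from Lemma \ref{lem:split}. Let $D=\lfloor c_0\log n\rfloor$, with $c_0>0$ so small that $|B_{3D}|^2\le n^{\eps/2}$.

\emph{Step 1: sets of diameter at most $D$.} Two noncommuting elements $\gamma_1,\gamma_2\in\G$ generate a free group of rank two, so $y=\gamma_1+\gamma_1^{-1}+\gamma_2+\gamma_2^{-1}$ has $\|\lambda(y)\|=2\sqrt3$. If they have a common fixed point, then $\|\pi_n(y)\|=4$. By \eqref{eq:long} and a union bound, with probability $1-O(n^{\eps-1})$ this happens for no noncommuting pair in $B_{3D}$.

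In that case, for each $i$ the elements of $B_{3D}$ that fix $i$ generate an abelian group $H$. The map $\gamma i\mapsto\gamma H$, for $\gamma\in B_{D+\ell}$, is well defined and injective. Hence for $E'\subset B_Di$, the operator $1_{E'}\phi(x)1_{E'}$ is a compression of the image of $x$ in $\ell^2(\G/H)$. As $H$ is amenable, its norm is at most $\|\lambda(x)\|\le1$.

By Lemma \ref{lem:split}, it remains to find $\delta>0$ such that with probability $1-O(1/n)$, all sets of at most $\delta n$ points are $(\eta,D)$-fragile.

\emph{Step 2: sets of at most $n^{3\alpha}$ points.} In the graph induced on such a set, grow a ball until the number of edges leaving it is at most $\eta$ times its size. Remove it and repeat. Until the ball stops growing, its size increases by a factor at least $1+\eta/4g$ at each step. Fix $\alpha$ so small that its radius is at most $D/2$. Then all these sets are fragile.

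\emph{Step 3: larger sets.} Apply \S\ref{sec:resample} with this $\alpha$ and $\theta=\eta/12$. Let $G$ be the graph on $[n]$ consisting of the edges recorded in the frame and, for each short segment, the $t$-edge that ends at its first point. It is a function of $(\mathcal F,t)$. Let $\mathcal A_0$ be the event that there are at least $cn$ segments of each length up to $L$, with $c$ as in Lemma \ref{lem:segments}.

For any $k$ given labeled edges, the $\Q$-measure of the event that $\mathcal A_0$ holds and $G$ contains them is at most $(C/n)^k$. Indeed, the edges of the frame come from independent uniform permutations, and the endpoints of the $t$-edges can be randomized by $G(\mathcal F)$. Fix $\eta'>0$, to be chosen below, and let $k=\lceil(1+\eta')m\rceil$. The $\Q$-measure of the event that $\mathcal A_0$ holds and some $m$ points span at least $k$ edges of $G$ is at most
\[
\binom nm\binom{2gm^2}{k}\Big(\frac Cn\Big)^k\le\big(C(m/n)^{\eta'}\big)^m\le2^{-m}
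\]
for $m\le\delta'n$, where $\delta'=\delta'(\eta')>0$. By Lemma \ref{lem:resample}, the $\P$-probability that $\Omega_0$ and $\mathcal A_0$ hold and the following statement fails is $O(1/n)$:
\begin{equation}\label{eq:sparse}
\text{any $m\in[n^{2\alpha},\delta'n]$ points span at most $(1+\eta')m$ edges of $G$.}
\end{equation}

Now let $\phi$ be as in Lemma \ref{lem:segments}, and let $n^{3\alpha}\le|E|\le\delta n$. Call an edge inside $E$ \emph{lost} if it is a $u$-edge starting in $I^\circ$, or a $t$-edge whose endpoint is in no short segment. The expected number of lost edges is at most $3\theta|E|$. So with probability at least $\frac13$ over $I$, the event $\mathcal A_0$ holds and at most $\eta|E|/2$ edges are lost. We show that together with \eqref{eq:sparse}, this makes $E$ fragile. It follows that a nonfragile $E$ exists with probability $O(1/n)$.

The endpoints of each edge that is not lost are joined by a path in $G$ of length at most $CL$. For a $t$-edge whose endpoint is $j$ steps from the start of its segment, use the path $w^jta^{-j}$. Let $E'$ consist of $E$ and the vertices of these paths. There is $C_1$, independent of $\eta'$, such that $|E'|\le C_1|E|$ and each edge of $G$ lies on at most $C_1$ of the paths. Put $\delta=\delta'/C_1$.

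Let $E''$ be the union of the components of $G|_{E'}$ that have more than $1/\eta'$ points. If $|E''|<n^{2\alpha}$, delete all its edges. Otherwise, by \eqref{eq:sparse}, deleting at most $2\eta'|E''|$ edges turns it into a forest. Deleting every $\lceil1/\eta'\rceil$th level of edges, at most $\eta'|E''|$ further edges for a suitable offset, leaves components of bounded diameter. Partition $E$ by the remaining components of $G|_{E'}$. The number of edges joining different parts is at most
\[
\eta|E|/2+3\eta'C_1^2|E|+O(n^{2\alpha}),
\]
which is at most $\eta|E|$ for $\eta'=\eta/(12C_1^2)$.
\end{proof}

\section{Matchings between entangled subspaces}\label{sec:match}

Fix $0<\kappa\le1$ and put $p=\lceil2+2/\kappa\rceil$. Let $\mathcal E$ be a finite dimensional Hilbert space. We omit tensor products with identity operators.

\begin{defn}\label{def:ent}
A contraction $V:\mathcal E\to\C^d\otimes\C^m$ is \emph{$r$-entangled} if $VV^*\le T$ for a self-adjoint operator $T=\sum_{s=1}^rA_s\otimes U_s$, where all $A_s$ and $U_s$ are contractions and
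\begin{equation}\label{eq:ent}
\big\|T|_{W\otimes\C^m}\big\|\le r^{-\kappa}\quad\text{for every subspace $W\subset\C^d$ with }\dim W\le r^{2p}.
\end{equation}
\end{defn}

If $V$ is $r$-entangled, then so is $(y\otimes D)V$ for any contractions $y$ and $D$.

\begin{prop}\label{prop:match}
For $0<\eta<1$ there are $c,r_0>0$, depending only on $\kappa$ and $\eta$, with the following property. Let $r\ge r_0$, $m\ge r^{12p}$ and $q>0$. Let $V_1,V_2$ be $r$-entangled, and suppose that $\|1_EV_1\|\le\eta$ whenever $|E|\le q$. If $\tau$ is a uniformly random $m\times m$ permutation matrix, then
\[
\P\big[\|V_2^*\tau V_1\|\ge4\eta\big]\le4\dim(\mathcal E)\,e^{m}\,r^{-cq}.
\]
\end{prop}

\subsection{A de Finetti inequality}

\begin{lem}\label{lem:finetti}
Let $O=\sum_{s=1}^NA_s\otimes D_s$ act on $\C^d\otimes\mathcal K$, where all $A_s,D_s$ are contractions, and let
\[
h=\sup_{\|z\|=1}\Big\|\sum_s\langle A_sz,z\rangle D_s\Big\|.
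\]
On $\C^d\otimes\mathcal K^{\otimes M}$, let $O^{(j)}$ act on $\C^d$ and the $j$th copy of $\mathcal K$. Then every state $\omega$ satisfies
\[
\Big|\frac1M\sum_{j=1}^M\omega(O^{(j)})\Big|\le h+\frac{2N^2}{\sqrt M}.
\]
\end{lem}

\begin{proof}
The $4N$ operators $(1\pm\Re D_s)/4N$ and $(1\pm\operatorname{Im}D_s)/4N$ are positive and sum to one. Calling them $P_o$, we have $D_s=\sum_o\zeta_s(o)P_o$ with $|\zeta_s(o)|\le2N$. Let $(o_1,\ldots,o_M)$ be random with law $\omega(1\otimes P_{o_1}\otimes\cdots\otimes P_{o_M})$. Let $\omega_j$ be the state on $\mathrm M_d(\C)$ proportional to $\omega(\,\cdot\otimes P_{o_1}\otimes\cdots\otimes P_{o_j}\otimes1)$. Then $\omega_j(A_s)$ is a martingale bounded by one, and
\[
\omega(O^{(j)})=\sum_s\E[\omega_j(A_s)\zeta_s(o_j)].
\]
Given $o_1,\ldots,o_{j-1}$, the conditional mean of $\zeta_s(o_j)$ is $\psi(D_s)$ for a state $\psi$ that does not depend on $s$. So if $\omega_j$ is replaced by $\omega_{j-1}$, the right side has modulus at most $h$. By orthogonality of martingale increments, $\sum_j\E|\omega_j(A_s)-\omega_{j-1}(A_s)|\le\sqrt M$. The replacements thus change the sum over $j$ by at most $2N^2\sqrt M$.
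\end{proof}

\subsection{The cost of a new edge}

Let $\mathcal M$ be the set of partial injections from $[m]$ to $[m]$, viewed as sets of pairs. On $\C^m\otimes\ell^2(\mathcal M)$ define a \emph{reading} operator and a \emph{creation} operator by
\begin{align*}
\mathsf R(e_i\otimes\delta_\mu)&=1_{i\in\operatorname{dom}\mu}\;e_{\mu(i)}\otimes\delta_\mu,\\
\mathsf C(e_i\otimes\delta_\mu)&=1_{i\notin\operatorname{dom}\mu}\;\frac1{\sqrt m}\sum_{j\notin\operatorname{im}\mu}e_j\otimes\delta_{\mu\cup\{(i,j)\}} .
\end{align*}
Define $\mathsf R'=\mathsf R^*$, and define $\mathsf C'$ like $\mathsf C$ with the roles of domain and image exchanged.

\begin{lem}\label{lem:create}
If $V$ is $r$-entangled, $r\ge r_0(\kappa)$ and $m\ge r^{12p}$, then $\|V^*\mathsf C\|$ and $\|V^*\mathsf C'\|$ are at most $r^{-\kappa/5}$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $\mathsf C$. Embed $\ell^2(\mathcal M)$ in $(\C e_0\oplus\C^m)^{\otimes m}$, where the $i$th factor, or \emph{register}, holds $e_{\mu(i)}$ if $\mu(i)$ is defined and the empty symbol $e_0$ otherwise. Write $e_{jk}^{(i)}$ for a matrix unit acting on register $i$, and put
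\[
\hat{\mathsf C}(e_i\otimes\Phi)=\frac1{\sqrt m}\sum_{j=1}^me_j\otimes e_{j0}^{(i)}\Phi .
\]
Then $\mathsf C$ is the compression of $\hat{\mathsf C}$ by a projection that acts on the registers only. Hence $\|V^*\mathsf C\|^2\le\|\hat{\mathsf C}^*T\hat{\mathsf C}\|$.

View $\hat{\mathsf C}^*T\hat{\mathsf C}$ as an $m\times m$ block matrix. Its $(i',i)$ entry is $K_{i'i}/m$, where
\[
K_{i'i}=\sum_sA_s\otimes\sum_{j,j'=1}^m(U_s)_{j'j}\,e_{0j'}^{(i')}e_{j0}^{(i)} .
\]
The diagonal entries are $\frac1m\sum_jT_{jj}\otimes e_{00}^{(i)}$, and have norm at most $r^{-\kappa}$ by \eqref{eq:ent}. For $i'\ne i$, the operator multiplying $A_s$ moves the content of register $i'$ to the empty register $i$ and applies the transpose $U_s^{\mathsf T}$ to it. In particular $\|K_{i'i}\|\le r$.

Let $Z$ be the off-diagonal part, which is self-adjoint. The norm of a positive block matrix is at most the sum of the norms of its diagonal blocks. So for some $i$,
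\begin{equation}\label{eq:closed}
\|Z\|^{2p}\le m\|(Z^{2p})_{ii}\|=\Big\|m^{1-2p}\sum K_{i\,i_{2p-1}}\cdots K_{i_2i_1}K_{i_1i}\Big\|,
\end{equation}
where consecutive indices in the sum are different. The terms in which $i,i_1,\ldots,i_{2p-1}$ are not all distinct contribute at most $4p^2r^{2p}/m$.

If the indices are distinct, the product first moves the content of $i_1$ to $i$, then that of $i_2$ to $i_1$, and so on, and finally moves the content of $i$ to $i_{2p-1}$. It therefore equals $e_{00}^{(i)}$ times the following operator on $\C^d$ and the registers $i_1,\ldots,i_{2p-1}$:
\[
O=\sum_{s_1,\ldots,s_{2p}}A_{s_{2p}}\cdots A_{s_1}\otimes\Sigma\,\big(U_{s_{2p}}^{\mathsf T}U_{s_1}^{\mathsf T}\otimes U_{s_2}^{\mathsf T}\otimes\cdots\otimes U_{s_{2p-1}}^{\mathsf T}\big).
\]
Here $\Sigma$ is a cyclic shift of the registers, and $U_s^{\mathsf T}e_0=0$.

We bound the quantity $h$ of Lemma \ref{lem:finetti} for this $O$. Fix a unit vector $z\in\C^d$ and the indices $s_1,s_{2p}$. Discard the unitary $\Sigma$ and the contraction in the first register, and transpose the operator on the remaining registers. What is left is a contraction composed with the restriction of
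\[
T^{(2p-1)}\cdots T^{(2)}
\]
to $\C A_{s_1}z\otimes(\C^m)^{\otimes(2p-2)}$, where $T^{(j)}$ acts on $\C^d$ and register $i_j$. Each factor multiplies the dimension of the relevant subspace of $\C^d$ by at most $r$, so \eqref{eq:ent} applies to each of them. Summing over $s_1,s_{2p}$ gives
\[
h\le r^2r^{-\kappa(2p-2)}\le r^{-\kappa p}.
\]

The average over tuples of distinct indices in $[m]\setminus\{i\}$ is an average of averages over $M=\lfloor(m-1)/(2p-1)\rfloor$ disjoint tuples. The operator in \eqref{eq:closed} is positive, so its norm is attained at a state. Lemma \ref{lem:finetti} with $N=r^{2p}$ now yields
\[
\|Z\|^{2p}\le r^{-\kappa p}+\frac{2r^{4p}}{\sqrt M}+\frac{4p^2r^{2p}}m\le3r^{-\kappa p}.
\]
Thus $\|V^*\mathsf C\|^2\le r^{-\kappa}+2r^{-\kappa/2}\le r^{-2\kappa/5}$ for large $r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:match}}

For $\tau\in S_m$, define a functional on $\ell^2(\mathcal M)$ by $\mathrm{ev}_\tau(\delta_\mu)=m^{|\mu|/2}1_{\mu\subset\tau}$. Directly from the definitions,
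\[
\mathrm{ev}_\tau\circ(\mathsf R+\mathsf C)=\tau\circ\mathrm{ev}_\tau,\qquad\mathrm{ev}_\tau\circ(\mathsf R'+\mathsf C')=\tau^*\circ\mathrm{ev}_\tau .
\]
There are $\binom mk\frac{m!}{(m-k)!}$ partial injections of size $k$, and each is contained in $\tau$ with probability $(m-k)!/m!$. So $\mathrm{ev}=\E\,\mathrm{ev}_\tau$ satisfies $\|\mathrm{ev}\|^2=\sum_{k\le m}m^k/k!\le e^m$. With $H=V_2^*\tau V_1$, we have for $\xi\in\mathcal E$
\[
\E(H^*H)^j\xi=\mathrm{ev}\Big[\big(V_1^*(\mathsf R'+\mathsf C')V_2\cdot V_2^*(\mathsf R+\mathsf C)V_1\big)^j(\xi\otimes\delta_\emptyset)\Big].
\]
Expand this into $4^j$ products of reading factors and creation factors. Take $r_0$ so large that $r^{-\kappa/5}\le\eta$.

If a product has more than $q$ creation factors, its norm is at most $r^{-\kappa q/5}$ by Lemma \ref{lem:create}. Otherwise only partial injections of size at most $q$ occur. On these, each reading factor has norm at most $\max_\mu\|1_{\operatorname{dom}\mu}V_1\|\le\eta$, so the product has norm at most $\eta^{2j}$ on $\mathcal E\otimes\delta_\emptyset$. For
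\[
j=\Big\lfloor\frac{\kappa q\log r}{10\log(1/\eta)}\Big\rfloor
\]
the second bound is the larger one, and so $\E\operatorname{Tr}(H^*H)^j\le\dim(\mathcal E)e^{m/2}(2\eta)^{2j}$. Markov's inequality gives $\P[\|H\|\ge4\eta]\le\dim(\mathcal E)e^{m/2}4^{-j}$, as required.\qed

\section{Eigenvectors and walls}\label{sec:walls}

\subsection{Walls and cavity functions}

Put a hyperbolic metric on the surface. Choose a chain of $2g$ nonseparating simple closed geodesics, in which consecutive curves cross once and the complement of the union is a disc. By the change of coordinates principle \cite[\S1.3]{FM}, each of them is the curve $a_1$ for some generating system as in \eqref{eq:pres}. Fix these $2g$ \emph{systems}, and let $F_1,\ldots,F_{2g}$ be the corresponding subgroups $F$ of \S\ref{sec:resample}.

If a nontrivial element is conjugate into $F_j$, its closed geodesic does not cross the $j$th curve. Since every closed geodesic crosses some curve of the chain,
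\begin{equation}\label{eq:free}
\G\text{ acts freely on }\G/F_1\times\cdots\times\G/F_{2g}.
\end{equation}

Once a system has been selected, balls, graphs and the letters $a,t,w,F$ refer to it. Choose $\ell'$ so that every normalized element has length at most $\ell'$ in every system.

The Bass--Serre tree of the HNN extension has vertex set $\G/F$ and base vertex $o=F$. The edge $e_0$ from $o$ to $t^{-1}o$ has stabilizer $\langle a\rangle$, and $\G$ is transitive on unoriented edges. For an oriented edge $e$, let $H_e$ be the set of $\gamma$ for which $\gamma^{-1}o$ lies on the side to which $e$ points. Put $H_+=H_{e_0}$ and $H_-=H_{\bar e_0}$, where the bar denotes reversal. Then $1\in H_-$ and $t\in H_+$. The edges of the Cayley graph between $H_-$ and $H_+$ are those from $a^j$ to $ta^j=w^jt$, for $j\in\Z$. In particular both sets are connected. The \emph{wall} is
\[
N=B_{\ell'}\langle a\rangle .
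\]
As $|a^j|=|j|$, we have $|N\cap B_j|\le C(j+1)$.

Consider now the following data: a unitary representation $\pi$ on a Hilbert space $\mathcal H$, and contractions $x_s=x_{s^{-1}}^*$ on $\mathcal H$ that commute with $\pi$, indexed by the elements $s$ of standard length at most $\ell$. For $h:\G\to\mathcal H$, put
\[
(\xx h)(\gamma)=\sum_sx_sh(s^{-1}\gamma).
\]
We assume that $\xx$ has norm at most one on $\ell^2(\G;\mathcal H)$, and that we are given a unit vector $\xi$ with
\begin{equation}\label{eq:eig}
\sum_sx_s\pi(s)\xi=\mu\xi,\qquad|\mu|\ge1+\eps .
\end{equation}
For normalized $x$, an eigenvector of $\phi(x)$ with such an eigenvalue gives an example.

The function $f(\gamma)=\pi(\gamma)^{-1}\xi$ is bounded and satisfies $\xx f=\mu f$. Define the \emph{cavity functions}
\[
f_R=(\xx_N/\mu)^R1_{N^c}f,\qquad\text{where }\xx_N=1_{N^c}\,\xx\,1_{N^c}.
\]
For $\mathbf y=\xx$ or $\xx_N$ and any function $h$, we have
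\begin{equation}\label{eq:prop}
\|1_{B_j}(\mathbf y/\mu)^Rh\|_2\le(1+\eps)^{-R}\|1_{B_{j+\ell'R}}h\|_2 .
\end{equation}
Since $f_1-f_0=-\mu^{-1}1_{N^c}\xx1_Nf$, it follows that
\[
\|1_{B_j}(f_{R+1}-f_R)\|_2\le C(1+\eps)^{-R}\sqrt{j+R+1}.
\]
So $f_R$ converges pointwise to a function $f_\infty$, at a rate that does not depend on the data, and
\begin{equation}\label{eq:slow}
\|1_{B_j}(f_R-f)\|_2\le C\sqrt{j+1}\qquad(0\le R\le\infty).
\end{equation}

\begin{prop}\label{prop:wall}
There are $\beta>0$ and $R_0\in\N$, depending only on $g,\ell,\eps$, with the following property. For any data as above, there are a system, elements $\gamma_\pm\in H_\pm\cap B_{R_0}$, and a product $y$ of at most $R_0$ of the $x_s$ (possibly empty), such that
\[
|\langle yf_\infty(\gamma_-),f_\infty(\gamma_+)\rangle|\ge\beta .
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:wall}}

Suppose not, and take an ultraproduct of counterexamples with $\beta\to0$ and $R_0\to\infty$. The norm condition on $\xx$ survives, as it can be tested on finitely supported functions. The formation of $f_\infty$ commutes with the ultraproduct, by the uniform rate of convergence. Let $\mathcal A$ be the unital $*$-algebra generated by the $x_s$. We have obtained data such that for every system,
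\begin{equation}\label{eq:orth}
\mathcal Af_\infty(H_-)\perp\mathcal Af_\infty(H_+).
\end{equation}
Replace $\mathcal H$ by the closed span of $\mathcal Af(\G)$, which is invariant under $\pi$ and $\mathcal A$. Fix a system.

\emph{Step 1: projections on the edges of the tree.} For an oriented edge $e$, the function $(\xx-\mu)1_{H_e}f$ is bounded and supported on a right translate of $N$. By \eqref{eq:prop}, the pointwise limit
\[
f^e=\lim_{R\to\infty}(\xx/\mu)^R1_{H_e}f
\]
exists, and $f^e+f^{\bar e}=f$. Let $Q_e$ be the projection onto the closed span of $\mathcal Af^e(\G)$. It commutes with $\mathcal A$. As $H_{\gamma e}=H_e\gamma^{-1}$ and $f(\,\cdot\,\gamma^{-1})=\pi(\gamma)f$, we have $Q_{\gamma e}=\pi(\gamma)Q_e\pi(\gamma)^*$.

By \eqref{eq:prop} and \eqref{eq:slow}, the limit $f^e$ does not change if $f$ is replaced by $f_\infty$. So if $H_e\subset H_\pm$, the values of $f^e$ lie in the closed span of $\mathcal Af_\infty(H_\pm)$. By \eqref{eq:orth} and transitivity on edges, $Q_eQ_{e'}=0$ whenever $H_e\cap H_{e'}=\emptyset$. It follows that for every edge $e$ and vertex $z$,
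\[
Q_e+Q_{\bar e}=1,\qquad P_z:=1-\sum_{e\text{ leaving }z}Q_e\ge0 .
\]

\emph{Step 2: almost equivariant isometries.} For vertices $v\ne z$, let $E_z^v=Q_e$, where $e$ is the last edge of the geodesic from $v$ to $z$. Let $E_v^v=1$. Then $E_z^v=P_z+\sum_{z'}E_{z'}^v$, where $z'$ runs over the children of $z$ when the tree is rooted at $v$. For $0<s<1$ and $j=\operatorname{dist}(v,z)$, put
\[
A_z^v=s^j\big((1-s)E_z^v+sP_z\big)=s^jE_z^v-s^{j+1}\sum_{z'}E_{z'}^v .
\]
These operators are positive, and their sum over $z$ telescopes to one. Therefore
\[
U^v\zeta=\sum_z(A_z^v)^{1/2}\zeta\otimes\delta_z
\]
defines an isometry $\mathcal H\to\mathcal H\otimes\ell^2(\G/F)$ that commutes with $\mathcal A$. If $\lambda_{\G/F}$ is the representation on $\ell^2(\G/F)$, then $(\pi\otimes\lambda_{\G/F})(\gamma)U^o=U^{\gamma o}\pi(\gamma)$.

Let $v,v'$ be adjacent. If $z\notin\{v,v'\}$, then $A_z^{v'}=s^{\pm1}A_z^v$. If $z\in\{v,v'\}$, both operators tend to $P_z$ in norm as $s\to1$. Hence $\|U^v-U^{v'}\|\to0$, and so for each $\gamma$,
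\[
\|(\pi\otimes\lambda_{\G/F})(\gamma)U^o-U^o\pi(\gamma)\|\to0\qquad(s\to1).
\]

\emph{Step 3: conclusion.} Compose these isometries for the $2g$ systems and let $s\to1$. With $\rho=\bigotimes_j\lambda_{\G/F_j}$, this gives
\[
\Big\|\sum_\gamma x_\gamma\pi(\gamma)\Big\|\le\Big\|\sum_\gamma x_\gamma\pi(\gamma)\otimes\rho(\gamma)\Big\| .
\]
By \eqref{eq:free}, $\rho$ is a multiple of $\lambda$. The unitary $\zeta\otimes\delta_\gamma\mapsto\pi(\gamma)^{-1}\zeta\otimes\delta_\gamma$ commutes with $\mathcal A$ and identifies the operator on the right with a direct sum of copies of $\xx$. Its norm is thus at most one, contrary to \eqref{eq:eig}.\qed

\section{The bootstrap}\label{sec:boot}

Let $\mathcal G_k$ be the event that $\|\pi_n(x')\|\le1+\eps/4$ for \emph{every} normalized $x'$ of dimension at most $k$.

\begin{prop}\label{prop:boot}
There are $c,C>0$, depending only on $g,\ell,\eps$, such that for $1\le k\le n$ and every normalized $x$ of dimension $d$,
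\[
\P\big[\mathcal G_k,\ \|\pi_n(x)\|\ge1+\eps\big]\le Cn^{\eps-1}+d\,C^nk^{-cn}.
\]
\end{prop}

Fix $x$ and write $X=\phi(x)$. For $Y\subset[n]$, put
\[
X_Y=1_YX1_Y,\qquad A_Y=1_YX(1-J)1_Y=\sum_\gamma x_\gamma\otimes1_Y(\phi(\gamma)-J)1_Y .
\]
Let $\Pi_Y$ be the spectral projection of $A_Y$ for the eigenvalues of modulus at least $1+\eps/2$. By telescoping, every $\zeta$ supported on $Y$ satisfies
\begin{equation}\label{eq:tele}
\|X_Y^j\zeta-A_Y^j\zeta\|\le C_j\max_{i<j}\|JX_Y^i\zeta\| .
\end{equation}

\subsection{Outliers are spread out and entangled}

We use \S\ref{sec:match} with $\kappa$ defined by $|B_\ell|^{-\kappa}=(1+\eps/4)/(1+\eps/2)$. In this subsection, balls refer to the standard generators.

\begin{lem}\label{lem:Pi}
Let $\phi$ satisfy \eqref{eq:small} and $\mathcal G_k$, and let $Y\subset[n]$.
\begin{enumerate}
\item For each $\eta>0$ there is $\delta=\delta(g,\ell,\eps,\eta)>0$ such that $\|1_E\Pi_Y\|\le\eta$ whenever $|E|\le\delta n$.
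\item If $k\ge k_0(g,\ell,\eps)$, then $\Pi_Y$ is $r$-entangled, where $r$ is the largest even power of $|B_\ell|$ that does not exceed $k^{1/(13p)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\Pi_Y=\Pi_Y1_Y$, it suffices to consider a unit vector $\zeta$ supported on $E\cap Y$. The vector $X_Y^i\zeta$ is supported on $B_{\ell i}E$. If $|B_{\ell j}|\delta\le\delta_0$, then \eqref{eq:small} and \eqref{eq:tele} give
\[
(1+\eps/2)^j\|\Pi_Y\zeta\|\le\|A_Y^j\zeta\|\le(1+\eps/4)^j+C_j\sqrt\delta .
\]
Choose $j$ and then $\delta$.

(2) Write $r=|B_\ell|^{2j}$ and take $T=(1+\eps/2)^{-2j}A_Y^{2j}\ge\Pi_Y$. This is a sum of $r$ tensor products of contractions. Let $\dim W\le r^{2p}$, and let $W'$ be the span of the images of $W$ under products of at most $2j$ coefficients of $x$. Then $\dim W'\le2r^{2p+1}\le k$. On $W\otimes\C^n$, the operator $A_Y^{2j}$ does not change if the coefficients are compressed to $W'$. The compressed element is normalized, so $\mathcal G_k$ gives \eqref{eq:ent}.
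\end{proof}

\subsection{Proof of Proposition \ref{prop:boot}}

By increasing $C$, we may assume that $k$ exceeds any given constant. If $\|\pi_n(x)\|\ge1+\eps$, then $X$ has a unit eigenvector $\xi$ with $J\xi=0$ and eigenvalue $\mu$, where $|\mu|\ge1+\eps$. Apply Proposition \ref{prop:wall} to it. There are boundedly many choices for the system, for $\gamma_\pm$ and for $y$. By a union bound we may fix them and, after multiplying $y$ by a fourth root of unity, consider only those $\phi$ that have such an eigenvector with
\begin{equation}\label{eq:corr}
\Re\langle yf_\infty(\gamma_-),f_\infty(\gamma_+)\rangle\ge\beta/2 .
\end{equation}

We will choose a large constant $R$, and then a small constant $\theta$. Until they are chosen, constants $C$ depend on neither, and constants $C_R$ depend on $R$ but not on $\theta$. Fix paths in the Cayley graph from $1$ to $\gamma_-$ inside $H_-$, and from $t$ to $\gamma_+$ inside $H_+$. Let $R'\ge R_0+\ell'(R+1)$ be such that $B_{R'}$ contains both paths. We use \S\ref{sec:resample} for the selected system, with $\alpha=\frac14$ and this $\theta$.

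Let $\mathcal B$ be the set of $\phi\in\mathcal G_k$ that have an eigenvector as in \eqref{eq:corr}, that satisfy \eqref{eq:small} and the conclusions of Lemma \ref{lem:segments}, and for which at most $n^{1-\eps}$ points are fixed by a nontrivial element of $B_{R'+L}$. By Proposition \ref{prop:small}, Lemma \ref{lem:segments} and \eqref{eq:fix}, the last three requirements fail with probability $O(n^{\eps-1})$. So it suffices to prove that $\P[\mathcal B]\le dC^nk^{-cn}$.

\medskip
\emph{Step 1: the cavity.} Fix $\phi\in\mathcal B$ and its eigenvector $\xi$. Sample $I$, and then \emph{select} each short segment independently with probability $\theta$. In Steps 1 and 2, probabilities refer to these choices only. Let $S$ be the preimage under $t$ of the union of the selected segments, and put
\[
K=B_{\ell'}(S\cup I),\qquad Y=[n]\setminus K,\qquad\xi'=(X_Y/\mu)^R1_Y\xi,\qquad\Delta=\|1_K\xi\| .
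\]
Each point lies in $S\cup I$ with probability at most $2\theta$, so $\E\Delta^2\le C\theta$. By Chebyshev's inequality, $|K|\le C\theta n$ with probability $1-o(1)$.

We have $\|(A_Y-\mu)1_Y\xi\|\le C\Delta$, and hence $\|(1-\Pi_Y)1_Y\xi\|\le C\Delta$. With $\varrho=(1+\eps/2)/(1+\eps)<1$, it follows that
\[
\|(1-\Pi_Y)(A_Y/\mu)^R1_Y\xi\|\le C\varrho^R\Delta .
\]
For $j\le R$, the vector $(X_Y/\mu)^j1_Y\xi-\xi$ is supported on $B_{\ell'R}K$ and has norm at most $C_R\Delta$. Since $J\xi=0$, we get $\|JX_Y^j1_Y\xi\|\le C_R\Delta\sqrt{|K|/n}$. Now \eqref{eq:tele} yields
\begin{equation}\label{eq:leak}
\E\|(1-\Pi_Y)\xi'\|^2\le C\varrho^{2R}\theta+C_R\theta^2+o(1).
\end{equation}

\emph{Step 2: the correlation is visible in the cavity.} Call $i$ \emph{isolated} if for all $\gamma\in B_{R'}$ we have $\gamma i\notin I$, and $\gamma i\in S$ exactly when $\gamma\in\langle a\rangle$. Let $S_0\subset S$ be the set of isolated points. If $i\in S_0$ and $\gamma\in B_{R_0+\ell'R}$, then $\gamma i\in K$ exactly when $\gamma\in N$. As $f(\gamma)_i=\xi_{\gamma i}$, the definitions of $\xi'$ and $f_R$ give
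\begin{equation}\label{eq:local}
\xi'_{\gamma_\pm i}=f_R(\gamma_\pm)_i\qquad(i\in S_0).
\end{equation}

Clearly $\P[i\in S_0]\le\theta$. We claim that $\P[i\in S_0]\ge\theta-C_R\theta^2$ outside a set $E_0$ of $o(n)$ points. Exclude the $i$ for which $ti$ is exceptional in Lemma \ref{lem:segments}(1), and those fixed by a nontrivial element of $B_{R'+L}$. For the other $i$, with probability at least $1-C_R\theta$, the set $I$ misses $B_{R'}i$, and $ti$ lies in a short segment with no cut within $R'$ steps. The points $t\gamma i$ with $\gamma\in B_{R'}\setminus\langle a\rangle$ then lie outside this segment, for otherwise $\gamma i=a^ji$ with $|j|<L$. With conditional probability at least $\theta(1-C_R\theta)$, the segment of $ti$ is selected and no segment containing one of these other points is. This proves the claim.

By Lemma \ref{lem:Pi}(1) with $Y=[n]$, the vector $\xi$ has norm $o(1)$ on any set of $o(n)$ points. So $\|1_{E_0}f_R(\gamma_\pm)\|=o(1)$. Also $\|f_R(\gamma_\pm)\|\le C$ by \eqref{eq:slow}. Define
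\[
\Lambda(\zeta)=\Re\sum_{i\in S_0}\langle y\zeta_{\gamma_-i},\zeta_{\gamma_+i}\rangle .
\]
For large $R$, we obtain from \eqref{eq:corr} and \eqref{eq:local} that
\[
\E\Lambda(\xi')\ge\beta\theta/3-C_R\theta^2-o(1),\qquad\E\sum_{i\in S_0}\|\xi'_{\gamma_\pm i}\|^2\le C\theta .
\]
By Cauchy--Schwarz and \eqref{eq:leak}, replacing $\xi'$ by $\Pi_Y\xi'$ changes $\E\Lambda$ by at most $C\varrho^R\theta+C_R\theta^{3/2}+o(1)$. Choose $R$ and then $\theta$ so that $\E\Lambda(\Pi_Y\xi')\ge\beta\theta/4$. From now on, constants may depend on both. Since $\|\xi'\|\le C$, we conclude that
\begin{equation}\label{eq:detect}
\P\big[\Lambda(\Pi_Y\xi')\ge\beta\theta/8\ \big|\ \phi\big]\ge c\qquad\text{for every }\phi\in\mathcal B .
\end{equation}

\emph{Step 3: a random matching.} Let $G'\le G(\mathcal F)$ be the subgroup that moves only selected segments. The \emph{class} of an outcome consists of the frame, the selection, and the coset $G't$. It determines $S$. It also determines all edges of the graph of $\phi$, except for the $t$-edges starting in $S$ and the $u$-edges starting in $I^\circ$. Call these exceptions \emph{hidden}.

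The set of endpoints of hidden edges is determined by the class, and therefore so is $K$. A path of length at most $\ell'$ that starts in $Y$ uses no hidden edge. Thus $A_Y$ and $\Pi_Y$ depend only on the class. We consider only classes that arise from some $\phi\in\mathcal B$, so that Lemma \ref{lem:Pi} applies to $\Pi_Y$.

Fix a representative $t_0$ of the coset in each class. For $h\le L$, number the selected segments of length $h$ by $1,\ldots,m_h$. For $0\le j<h$, let $z_s$ be the point of the $s$th segment that is $j$ steps from its start, and put $i_s=t_0^{-1}z_s$. Then $ti_s=z_{\tau_h(s)}$ for a permutation $\tau_h\in S_{m_h}$. Extend $\Q$ by making the selection in the same way. Under $\Q$, the permutation $\tau_h$ is uniform given the class.

For a set $Z\subset[n]$, define $D_1,D_2:\C^n\to\C^{m_h}$ by
\[
(D_1\zeta)_s=1_{i_s\in Z}\,\zeta_{\gamma_-i_s},\qquad(D_2\zeta)_s=\zeta_{\gamma_+t^{-1}z_s}.
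\]
Here the two points are reached by following our two fixed paths, from $i_s$ and from $z_s$ respectively, and a coordinate is set to zero if its path requires a hidden edge. These are partial permutation matrices, determined by the class and $h,j,Z$. Put
\[
V_1=(y\otimes D_1)\Pi_Y,\qquad V_2=(1\otimes D_2)\Pi_Y .
\]
If $i$ is isolated, the paths from $i$ and from $ti$ use no hidden edge, because such an edge would correspond to an edge between $H_-$ and $H_+$. So for $Z=S_0$,
\[
\Lambda(\Pi_Y\xi')=\Re\sum_{h,j}\langle\tau_hV_1\xi',V_2\xi'\rangle .
\]
Consequently there is a constant $\eta\in(0,1)$ such that the event in \eqref{eq:detect} implies the event
\[
\mathcal A:\qquad\|V_2^*\tau_hV_1\|\ge4\eta\quad\text{for some }h,j,Z .
\]

Take $\delta$ from Lemma \ref{lem:Pi}(1) for this $\eta$. If $m_h\le\delta n$, then $\|V_1\|\le\eta$ and the inequality is impossible. Otherwise $m_h\ge n^{12/13}\ge r^{12p}$, where $r\ge ck^{1/(13p)}$ is given by Lemma \ref{lem:Pi}(2). Proposition \ref{prop:match} then applies with $q=\delta n$ and $\mathcal E=\C^d\otimes\C^n$. A union bound over $h,j,Z$ gives
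\[
\Q[\mathcal A]\le L^22^n\cdot4dn\,e^nr^{-c\delta n}\le d\,C^nk^{-cn}.
\]
The law of the selection depends only on the frame, so Lemma \ref{lem:resample} remains valid when the selection is included. With \eqref{eq:detect}, it gives $c\,\P[\mathcal B]\le n^{3\nu}\Q[\mathcal A]$. As $n^{3\nu}=e^{o(n)}$, the proposition follows.\qed

\section{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $x$ by $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$ and scaling, we may assume that $x$ is normalized and $\|\lambda(x)\|=1$.

\emph{Upper bound.} The normalized elements of dimension $k$ form the unit ball of a real normed space of dimension at most $Ck^2$. Let $x^{(k)}$ be the direct sum of the elements of an $\eps/20$-net of this ball of size at most $e^{Ck^2}$. Then $x^{(k)}$ is normalized and has dimension at most $e^{Ck^2}$. As $(1+\eps/20)/(1-\eps/20)\le1+\eps/4$,
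\begin{equation}\label{eq:net}
\P[\mathcal G_k^c]\le\P\big[\|\pi_n(x^{(k)})\|\ge1+\eps/20\big].
\end{equation}

First take $k$ to be a constant so large that $Ck^{-c}\le e^{-2}$ in Proposition \ref{prop:boot}. By \eqref{eq:MPvH} and \eqref{eq:net}, we have $\P[\mathcal G_k^c]=O(1/n)$. Hence
\begin{equation}\label{eq:round}
\P\big[\|\pi_n(x)\|\ge1+\eps\big]\le Cn^{\eps-1}
\end{equation}
for all normalized $x$ of dimension at most $e^n$. This has been proved for every $\eps\in(0,1)$.

Next take $k=\lfloor n^{1/3}\rfloor$. Then $x^{(k)}$ has dimension at most $e^n$. So \eqref{eq:round} with $\eps/20$ in place of $\eps$, together with \eqref{eq:net}, gives $\P[\mathcal G_k^c]\le Cn^{\eps-1}$. A second application of Proposition \ref{prop:boot} proves \eqref{eq:round} for $d\le n^{cn/4}$, where $c$ is the constant of that proposition.

\emph{Lower bound.} The Cayley graph of $\G$ is planar and has bounded degree. By the planar separator theorem \cite{LT}, for each $\eta>0$ all its finite subsets are $(\eta,D)$-fragile for some constant $D$. Lemma \ref{lem:split} and right translation give a constant $D$, independent of $d$, such that $\|1_{B_D}\lambda(x)1_{B_D}\|\ge1-\eps/4$. By \eqref{eq:fix}, with probability $1-O(1/n)$ some point $i$ is fixed by no nontrivial element of $B_{2D+2\ell}$. For $E=B_Di$, the operator $1_E\phi(x)1_E$ is then a copy of $1_{B_D}\lambda(x)1_{B_D}$. Since $\|J1_E\|=O(n^{-1/2})$, we get $\|\pi_n(x)\|\ge1-\eps$.
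\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix an integer $h>3/c$. For each cycle type with at most $n/h$ cycles, fix a permutation $\sigma\in S_n$ of that type. Fix also a set $E$ of at most $2n/h$ points that meets $\{i,\sigma i,\ldots,\sigma^{h-1}i\}$ for every $i$. Consider all labeled graphs $G$ on $[n]$ whose $a_1$-edges are given by one of these $\sigma$, and whose $a_2$-edges are given by an injection $E\to[n]$. There are at most $2^nn^{2n/h}$ of them. Put
\[
x_G=\sum_{s\in\{a_1,a_2\}}\ \sum_{s\text{-edges }i\to j}\frac{e_{ji}\otimes s+e_{ij}\otimes s^{-1}}{\sqrt{\deg i\,\deg j}},\qquad x_n=\bigoplus_Gx_G .
\]
For large $n$, the dimension of $x_n$ is at most $n^{cn}$.

Since $a_1,a_2$ freely generate a subgroup of $\G$, the operator $\lambda(x_G)$ is the normalized adjacency operator of a forest that covers $G$. In this forest all degrees lie between $2$ and $4$, and no path has $h$ consecutive vertices of degree $2$. A finite subtree with $m$ vertices has $2+\sum(\deg-2)\ge c_hm$ boundary edges. By Cheeger's inequality \cite[Ch.~6]{LP}, $\|\lambda(x_n)\|\le1-\eps$ for some $\eps=\eps(h)>0$.

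By Lemma \ref{lem:cycles}, with probability tending to one some $G$ embeds in the graph of $\phi$ through a bijection $\iota$. The vector $\sum_i\sqrt{\deg i}\,e_i\otimes e_{\iota(i)}$ is then fixed by $\phi(x_G)$. So is its image under $1-J$, which is nonzero. Hence $\|\pi_n(x_n)\|\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
For the free group of rank $r$, take $g=r+2$. The elements $a_1,\ldots,a_r$ freely generate a subgroup of $\G$, on which $\lambda$ restricts to a multiple of the regular representation. By the Frobenius formula and \eqref{eq:zeta}, each even permutation $\sigma$ is a product of two commutators in
\[
n!^3\sum_\chi\frac{\chi(\sigma)}{\chi(1)^3}=n!^3\big(2+O(n^{-2})\big)
\]
ways. So the law of $(\phi(a_1),\ldots,\phi(a_r))$ has density $1+O(n^{-2})$ with respect to the uniform measure on $S_n^r$, and Theorem \ref{thm:main} carries over. So does Theorem \ref{thm:sharp}, because its examples involve only $a_1$ and $a_2$.
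\end{proof}

\begin{thebibliography}{CGTvH26}
\small
\bibitem[BC19]{BC19} C.~Bordenave and B.~Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).
\bibitem[BC23]{BC23} C.~Bordenave and B.~Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.
\bibitem[BCY11]{BCY} F.~Brand\~ao, M.~Christandl, and J.~Yard, \emph{Faithful squashed entanglement}, Comm. Math. Phys. 306 (2011).
\bibitem[BH17]{BH} F.~Brand\~ao and A.~Harrow, \emph{Quantum de Finetti theorems under local measurements with applications}, Comm. Math. Phys. 353 (2017).
\bibitem[Car25]{Car} J.~Carolan, \emph{Compressed permutation oracles}, arXiv:2509.18586.
\bibitem[Cas24]{Cas} E.~Cassidy, \emph{Random permutations acting on $k$-tuples have near-optimal spectral gap and $k=\mathrm{poly}(n)$}, arXiv:2412.13941.
\bibitem[CGTvH26]{CGTvH} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp, and R.~van Handel, \emph{A new approach to strong convergence}, Ann. of Math. 203 (2026).
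\bibitem[CGvH24]{CGvH} C.-F.~Chen, J.~Garza-Vargas, and R.~van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.
\bibitem[Ele21]{Ele} G.~Elek, \emph{Uniform local amenability implies property A}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem[ES11]{ES} G.~Elek and E.~Szab\'o, \emph{Sofic representations of amenable groups}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[HY24]{HY} J.~Huang and H.-T.~Yau, \emph{Spectrum of random $d$-regular graphs up to the edge}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[JV84]{JV} P.~Julg and A.~Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbf Q_p)$, and the action on the associated tree}, J. Funct. Anal. 58 (1984).
\bibitem[LP16]{LP} R.~Lyons and Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.
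\bibitem[LS04]{LS} M.~Liebeck and A.~Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004).
\bibitem[LT80]{LT} R.~Lipton and R.~Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
\bibitem[MdlS24]{MdlS} M.~Magee and M.~de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, arXiv:2409.03626.
\bibitem[MH24]{MH} F.~Ma and H.-Y.~Huang, \emph{How to construct random unitaries}, arXiv:2410.10116.
\bibitem[MP23]{MP} M.~Magee and D.~Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi 11 (2023).
\bibitem[MPvH25]{MPvH} M.~Magee, D.~Puder, and R.~van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.
\bibitem[Par26]{Par} F.~Parraud, \emph{The tail probability of the norm of polynomials in random permutations}, arXiv:2612.40313.
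\bibitem[Pis14]{Pis} G.~Pisier, \emph{Random matrices and subexponential operator spaces}, Israel J. Math. 203 (2014).
\bibitem[PS86]{PS} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).
\bibitem[RW\v Z23]{RWZ} M.~Romero, M.~Wrochna, and S.~\v Zivn\'y, \emph{Pliability and approximating Max-CSPs}, J. ACM 70 (2023).
\bibitem[vH25]{vH} R.~van Handel, \emph{The strong convergence phenomenon}, arXiv:2507.00346.
\bibitem[Zha19]{Zha} M.~Zhandry, \emph{How to record quantum queries, and applications to quantum indifferentiability}, CRYPTO 2019.
\end{thebibliography}

\end{document}
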